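\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\Real}{\mathbb R}
\newcommand{\Cx}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title[A genus bound and its applications]{A genus bound for calibrated and pseudoholomorphic surfaces and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the energy of a simple closed pseudoholomorphic curve bounds its genus and the number of its singular points, for every almost complex structure and in every dimension. The bound is explicit and its quadratic order is optimal. It also holds for calibrated harmonic maps. Thus bubble tree compactness for simple curves needs no assumption on the domain. As applications, we bound the genus of special Lagrangian and associative cones by their density, and we prove two estimates for general minimal surfaces.
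\end{abstract}
\maketitle

\section{Introduction}
Let $\Sigma$ be a closed connected Riemann surface and $N$ a closed Riemannian manifold. The energy of a map $u:\Sigma\to N$ is
\begin{equation*}
E(u)=\frac12\int_\Sigma\abs{\nabla u}^2 .
\end{equation*}
A nonconstant weakly conformal critical point of $E$ is a branched minimal immersion, and its energy is its area. A sequence of harmonic maps with bounded energy on a fixed surface subconverges to a bubble tree (\cite{SU}, \cite{PW}, \cite{Parker}). Yin \cite{Yin} found an expansion of such a sequence on the neck. He deduced restrictions on the way a bubble is attached, and an upper bound for the index plus nullity. These results were developed further in \cite{DGR}, \cite{HiL}, \cite{Rupflin}, \cite{DRS} and \cite{QY}. Throughout this theory, the topological type of the domain is fixed in advance.

In general it has to be: Lawson's minimal surfaces $\xi_{g,1}\subset S^3$ have arbitrary genus and area less than $8\pi$ (\cite{Lawson}, \cite{Kusner}). On the other hand, by the classical bound of Castelnuovo, the area of an algebraic curve in $\Cx P^n$ controls its genus. This leads to the question: for which harmonic maps does the energy alone control the domain?

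The natural candidates are the calibrated maps, which minimize the energy in their homology class. They include the pseudoholomorphic curves in symplectic manifolds, for which the question was posed and studied by Doan and Walpuski \cite{DW1}. In real dimension four, the answer follows from the adjunction inequality (\cite{McDuff}, \cite{MW}). In dimension at least eight, the index formula gives a bound if the almost complex structure $J$ is generic. In dimension six, \cite{DW1} obtains a bound under a rigidity hypothesis on $J$, which is generic by \cite{Wendl}. That proof is by compactness and gives no estimate. To our knowledge, no bound was known for arbitrary $J$ in dimension six or more.

We answer the question for all these maps at once. Let $A$ be a smooth field of real $k\times k$ matrices on $\Real^k$ such that, for some $\ell>0$ and in the operator norm,
\begin{equation}\label{eqn:lip}
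\norm{A(p)-A(q)}\le \ell\abs{p-q}\qquad\text{for all } p,q\in\Real^k .
\end{equation}
Denote the complex structure of $\Sigma$ by $j$. We call a smooth map $u:\Sigma\to\Real^k$ an \emph{$A$-curve} if
\begin{equation}\label{eqn:main}
du\circ j=A(u)\circ du .
\end{equation}
After an isometric embedding of the target, pseudoholomorphic curves and calibrated surfaces in compact manifolds are $A$-curves (see Section \ref{sub:examples}). The singularities of $u$ are recorded by
\begin{equation*}
Z(u)=\set{(x,y):\ x\ne y,\ u(x)=u(y)}\cup\set{(x,x):\ du(x)=0}\subset\Sigma\times\Sigma .
\end{equation*}
We say that $u$ is \emph{simple} if $Z(u)$ is finite. Every nonconstant $A$-curve is a branched cover of a simple one. Branched covers of fixed degree have unbounded genus, so only simple curves can satisfy a genus bound.

\begin{thm}\label{thm:main1}
Suppose that $A$ satisfies \eqref{eqn:lip} and set $\Lambda=\ell^2/\pi$.

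(i) If $u$ is a simple $A$-curve defined on a closed connected Riemann surface of genus $g$, then $\Lambda E(u)\ge1$ and
\begin{equation}\label{eqn:genus}
g+\frac12\#Z(u)\le\left(\Lambda E(u)-1\right)^2 .
\end{equation}

(ii) If $u_1$ and $u_2$ are two such curves with different images, then
\begin{equation}\label{eqn:bezout}
\#\set{(x,y):\ u_1(x)=u_2(y)}\le 2\Lambda^2E(u_1)E(u_2).
\end{equation}
\end{thm}

No integrability, tameness or genericity is assumed, and the constant does not depend on the dimension.

\begin{rem}
Smooth curves of degree $d$ in $\Cx P^2$ have energy proportional to $d$ and genus $(d-1)(d-2)/2$. Together with B\'ezout's theorem, this shows that the order of growth is optimal in both estimates. There is no local version of \eqref{eqn:genus}. Indeed, the curves $\set{w^2=e^{-2m}\sin mz,\ \abs z<1}\subset\Cx^2$ have bounded area, while their genus tends to infinity with $m$.
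\end{rem}

The proof of Theorem \ref{thm:main1} takes place on the complex surface $\Sigma\times\Sigma$. Its algebraic model is the computation of the genus from the secant map, as in the double point formula (see \cite[Section 9.3]{Fulton}). Bounding the number of base points by a self-intersection number is also classical (see \cite{Demailly}). In our setting the secant map is not holomorphic, but its $\db$-derivative is bounded by the energy density. The key lemma (Lemma \ref{lem:key}) shows that this suffices. The point is that, on a complex surface, the $(2,0)$ and $(0,2)$ parts of a real two-form can only increase its square.

Our first application removes the genus hypothesis from Gromov's compactness theorem for simple curves.

\begin{cor}\label{cor:compact}
Let $X$ be a closed Riemannian manifold with an almost complex structure $J$. There is a constant $C$ such that every simple closed $J$-holomorphic curve $u$ of genus $g$ satisfies
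\begin{equation*}
g+\frac12\#Z(u)\le C E(u)^2 .
\end{equation*}
The constant depends only on $X$ and an upper bound for $\norm{J}_{C^1}$. The same estimate holds for simple branched surfaces calibrated by a smooth two-form of comass at most one, closed or not, with the form in place of $J$.

Suppose moreover that $J_i\to J$ smoothly and that $u_i$ are simple $J_i$-holomorphic curves on arbitrary closed connected surfaces, with $E(u_i)\le E_0$. Then a subsequence converges to a stable $J$-holomorphic map, and at most $3CE_0^2$ necks develop.
\end{cor}

\begin{rem}
Let $\beta$ be a primitive homology class with $c_1(\beta)=0$ in a closed symplectic six-manifold $(X,\Omega)$. The Gopakumar--Vafa invariant of class $\beta$ and genus $g$ is a signed count of embedded curves for generic $J$ (\cite{Zinger}, \cite{DW2}). By Corollary \ref{cor:compact}, it vanishes for $g>C\,\Omega(\beta)^2$, with $C$ independent of $\beta$. For these classes, this makes the finiteness theorem of \cite{DIW} effective.
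\end{rem}

The second application is to three-dimensional calibrated cones \cite{HL}. Their links are conformal harmonic maps into spheres.

\begin{cor}\label{cor:cone}
Consider a cone in $\Real^k$ calibrated by a constant three-form, for example a special Lagrangian cone in $\Cx^3$ or an associative cone in $\Real^7$. If its link is a smooth closed connected surface of genus $g$ and its density at the vertex is $\Theta$, then
\begin{equation*}
g\le(4\Theta-1)^2 .
\end{equation*}
\end{cor}

Hence a bound on the density leaves only finitely many topological types. The cones over Lawson's surfaces show that this fails for minimal cones in general.

Theorem \ref{thm:main1} also applies to arbitrary minimal surfaces, because their Gauss lifts satisfy \eqref{eqn:main}. We call a nonconstant weakly conformal harmonic map \emph{prime} if it does not factor through a holomorphic map of degree greater than one. Its tangent plane extends smoothly across the branch points.

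\begin{thm}\label{thm:main2}
Let $N$ be a closed Riemannian manifold of dimension at least three. Let $u_1$ and $u_2$ be prime weakly conformal harmonic maps into $N$ with different images, defined on closed connected surfaces of genus $g_1$ and $g_2$. Then the number of pairs $(x,y)$ at which $u_1(x)=u_2(y)$ and the tangent planes coincide is at most
\begin{equation*}
C(N)\left(E(u_1)+g_1\right)\left(E(u_2)+g_2\right).
\end{equation*}
\end{thm}

This has a consequence for the neck analysis. Suppose that $\dim N=3$ and that a sequence of weakly conformal harmonic maps converges to $u_\infty$ with a single bubble $\omega$. It is proved in \cite{Yin} that $u_\infty$ and $\omega$ are tangent at the touching point, provided that both are immersed there. So if they are prime and have different images, there are at most $C(E(u_\infty)+g)E(\omega)$ pairs of immersed points at which a neck can join them, where $g$ is the genus of the domain of $u_\infty$.

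When $N$ is an oriented four-manifold, let $T$ and $\nu$ be the tangent plane bundle and the normal bundle of $u$. We use their Euler numbers to define the twistor degrees
\begin{equation*}
\tau_\pm(u)=e(T)\pm e(\nu).
\end{equation*}

\begin{thm}\label{thm:main3}
Let $N$ be a closed oriented Riemannian four-manifold and let $u$ be a prime weakly conformal harmonic map into $N$ from a closed connected surface of genus $g$. Then
\begin{equation*}
g\le C(N)\left(E(u)+\min\set{\abs{\tau_+(u)},\abs{\tau_-(u)}}\right)^2 .
\end{equation*}
If $J_0$ is an orthogonal almost complex structure on $N$ and no tangent plane of $u$ is a $J_0$-complex line with the reversed orientation, then $g\le C(N,J_0)E(u)^2$.
\end{thm}

The last statement covers the symplectic and the Lagrangian minimal surfaces in almost K\"ahler four-manifolds, with arbitrary self-intersections and branch points.

\begin{rem}
One may ask whether the area and the Morse index together bound the genus of a minimal surface in any codimension. We do not settle this. See \cite{CZ} for the lack of a priori estimates for stable surfaces in higher codimension.
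\end{rem}

Section \ref{sec:pre} recalls the facts about pseudoholomorphic curves that we need. The key lemma is proved in Section \ref{sec:key}. In Section \ref{sec:proof} we deduce Theorem \ref{thm:main1} and its two corollaries. Theorems \ref{thm:main2} and \ref{thm:main3} are proved in Section \ref{sec:minimal}.

\section{Preliminaries}\label{sec:pre}
All Riemann surfaces below are closed and connected.

\subsection{The equation on a manifold}\label{sub:examples}
Let $X$ be a closed Riemannian manifold and $A_0$ a smooth section of $\mathrm{End}(TX)$. Embed $X$ isometrically in $\Real^k$, and let $A_0$ act by zero on normal vectors. Using the nearest point projection and a fixed cut-off function, we extend $A_0$ to a compactly supported matrix field $A$ on $\Real^k$. It satisfies \eqref{eqn:lip} with $\ell\le C(X)\norm{A_0}_{C^1}$. A map $u:\Sigma\to X$ with $du\circ j=A_0\circ du$ is then an $A$-curve with the same energy. In particular, Theorem \ref{thm:main1} applies to such maps.

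Taking $A_0=J$ gives the $J$-holomorphic curves. For calibrated surfaces, let $\phi$ be a two-form of comass at most one, and define $A_0$ by $\langle A_0v,w\rangle=\phi(v,w)$. Then $\norm{A_0}\le1$. If $e_1,e_2$ are orthonormal and $\phi(e_1,e_2)=1$, the equality case of the Cauchy--Schwarz inequality gives
\begin{equation}\label{eqn:calibrated}
A_0e_1=e_2,\qquad A_0e_2=-e_1 .
\end{equation}
Hence a weakly conformal map $u$ for which $u^*\phi$ is the area form satisfies $du\circ j=A_0\circ du$. If $d\phi=0$, it minimizes the energy in its homology class and is therefore harmonic.

\subsection{Known results on pseudoholomorphic curves}
The following facts hold for any smooth almost complex structure; see \cite{MW} and \cite[Sections 2.4, 2.5 and Appendix E]{MS}.

\begin{lem}\label{lem:simple}
Every nonconstant $J$-holomorphic curve can be written as $u'\circ\varphi$, where $\varphi$ is a holomorphic map of Riemann surfaces and $u'$ is a $J$-holomorphic curve for which $Z(u')$ is finite. If $u_1$ and $u_2$ are simple and have different images, then $u_1(x)=u_2(y)$ for only finitely many pairs $(x,y)$.
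\end{lem}

The lemma holds for $A$-curves as well. Indeed,
\begin{equation*}
J(p,p')=\begin{pmatrix}A(p)&-I\\ I+A(p)^2&-A(p)\end{pmatrix}
\end{equation*}
is an almost complex structure on $\Real^k\times\Real^k$. Equation \eqref{eqn:main} implies $(I+A^2)du=0$, so $u$ is an $A$-curve if and only if $(u,0)$ is $J$-holomorphic. A reduction of this kind for semi-calibrated surfaces is due to Bellettini \cite{Bellettini}.

We also use Gromov's compactness theorem (\cite{Gromov}, \cite{PW}, \cite{Hummel}) in the following form. Let $J_i\to J$ smoothly on a closed manifold, and let $u_i$ be nonconstant $J_i$-holomorphic curves of a fixed genus $g$ with bounded energy. Then a subsequence converges, without loss of energy, to a stable $J$-holomorphic map on a connected nodal surface of arithmetic genus $g$. The necks correspond to the nodes.

\section{The key lemma on a complex surface}\label{sec:key}
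Let $S$ be a compact complex surface, with complex structure again denoted by $j$, and let $L\to S$ be a holomorphic line bundle. In a local holomorphic frame, a section $F$ of $L^{\oplus m}$ is a $\Cx^m$-valued function. For a real tangent vector $\xi$, we set
\begin{equation*}
\db F(\xi)=\frac12\left(dF(\xi)+i\,dF(j\xi)\right).
\end{equation*}
The ratio $|\db F(\xi)|/\abs F$ does not depend on the frame.

\begin{lem}\label{lem:key}
Let $\theta$ be a smooth, closed, semi-positive real $(1,1)$-form on $S$. Let $F$ be a Lipschitz section of $L^{\oplus m}$ with finitely many zeros. Suppose that, at almost every point and for every $\xi$,
\begin{equation}\label{eqn:hyp}
|\db F(\xi)|^2\le\pi\,\theta(\xi,j\xi)\abs F^2 .
\end{equation}
Then
\begin{equation*}
\#F^{-1}(0)\le\int_S\left(c_1(L)+\theta\right)^2 .
\end{equation*}
\end{lem}

In Section \ref{sub:nozero} we treat sections without zeros. In Section \ref{sub:keyproof} we remove the zeros of $F$ by adding small components, and show that each of them contributes at least one to the integral.

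\subsection{Sections without zeros}\label{sub:nozero}
Let $\Omega_{FS}$ be the Fubini--Study form, normalized so that a line has area one. Where a Lipschitz section $G$ of $L^{\oplus m}$ does not vanish, it defines a locally Lipschitz map $[G]$ into $\Cx P^{m-1}$. We write
\begin{equation*}
\eta_G=[G]^*\Omega_{FS}.
\end{equation*}

\begin{lem}\label{lem:total}
If $G$ has no zeros, then $\int_S(\eta_G+\theta)^2=\int_S(c_1(L)+\theta)^2$.
\end{lem}
\begin{proof}
The section $G$ identifies $L^{-1}$ with the pullback of the tautological bundle by $[G]$. So if $G$ is smooth, $\eta_G$ is a closed form representing $c_1(L)$, and the identity follows. In general, mollification gives smooth sections that converge to $G$ uniformly, with derivatives that are uniformly bounded and converge almost everywhere. We conclude by dominated convergence.
\end{proof}

\begin{lem}\label{lem:positive}
At a point where $G$ is differentiable, is nonzero and satisfies \eqref{eqn:hyp}, we have $(\eta_G+\theta)^2\ge0$.
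\end{lem}
\begin{proof}
Write $dG(\xi)=a+b$ with $b=\db G(\xi)$, so that $dG(j\xi)=i(a-b)$. Let $\perp$ denote the projection onto the Hermitian orthogonal complement of $G$. The definition of $\Omega_{FS}$ and \eqref{eqn:hyp} give
\begin{equation}\label{eqn:eta}
\eta_G(\xi,j\xi)=\frac{|a^\perp|^2-|b^\perp|^2}{\pi\abs G^2}\ge-\theta(\xi,j\xi).
\end{equation}
Decompose the real form $\eta_G+\theta$ by type,
\begin{equation*}
\eta_G+\theta=\alpha+\beta+\bar\beta,
\end{equation*}
where $\alpha$ is of type $(1,1)$ and $\beta$ is of type $(2,0)$. Since $\beta(\xi,j\xi)=i\beta(\xi,\xi)=0$, inequality \eqref{eqn:eta} says that $\alpha$ is semi-positive. Hence $\alpha^2\ge0$. As $S$ has complex dimension two,
\begin{equation*}
(\eta_G+\theta)^2=\alpha^2+2\beta\wedge\bar\beta .
\end{equation*}
Finally, if $\beta=c\,dz_1\wedge dz_2$, then $\beta\wedge\bar\beta=4\abs c^2dx_1\wedge dy_1\wedge dx_2\wedge dy_2\ge0$.
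\end{proof}

\subsection{The proof of the key lemma}\label{sub:keyproof}
Around each zero $p$ of $F$, choose holomorphic coordinates $z=(z_1,z_2)$ centered at $p$ and a holomorphic frame of $L$. We arrange that both are defined near the closed ball $\set{\abs z\le2}$, and that these balls are disjoint. Let $\chi(z)$ be a smooth function supported in $\set{\abs z<2}$ and equal to one on $B_p=\set{\abs z\le1}$. For $\epsilon,\tau>0$, define a section of $L^{\oplus(m+3)}$ by
\begin{equation*}
G_{\epsilon,\tau}=\left(F,\ \epsilon\chi z_1,\ \epsilon\chi z_2,\ \tau\chi\right)
\end{equation*}
in each ball, and by $(F,0,0,0)$ elsewhere. It is Lipschitz and has no zeros. Set
\begin{equation*}
\sigma_{\epsilon,\tau}=(\eta_{G_{\epsilon,\tau}}+\theta)^2,
\end{equation*}
and let $W$ be the union of the shells $\set{1\le\abs z\le2}$.

Outside $W$, the added components are holomorphic, so $G_{\epsilon,\tau}$ satisfies \eqref{eqn:hyp}. Lemma \ref{lem:positive} gives
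\begin{equation}\label{eqn:outside}
\sigma_{\epsilon,\tau}\ge0\qquad\text{almost everywhere on } S\setminus W.
\end{equation}
On $W$, the section $F$ is bounded away from zero, and $G_{\epsilon,\tau}\to(F,0,0,0)$ in the Lipschitz norm as $(\epsilon,\tau)\to0$. Hence $\sigma_{\epsilon,\tau}\to(\eta_F+\theta)^2$ in $L^\infty(W)$. By Lemma \ref{lem:positive} again,
\begin{equation}\label{eqn:shell}
\liminf_{(\epsilon,\tau)\to0}\int_W\sigma_{\epsilon,\tau}\ge0 .
\end{equation}

We claim that, for each fixed $\epsilon>0$ and each zero $p$,
\begin{equation}\label{eqn:mass}
\liminf_{\tau\to0}\int_{B_p}\sigma_{\epsilon,\tau}\ge1 .
\end{equation}
To see this, put $z=\tau\zeta$ and $F_\tau(\zeta)=\tau^{-1}F(\tau\zeta)$. In the variable $\zeta$, the map $[G_{\epsilon,\tau}]$ on $B_p$ becomes
\begin{equation*}
h_\tau(\zeta)=[F_\tau(\zeta):\epsilon\zeta_1:\epsilon\zeta_2:1].
\end{equation*}
The functions $F_\tau$ vanish at the origin and have uniformly bounded Lipschitz constants. By \eqref{eqn:hyp},
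\begin{equation*}
|\db F_\tau|(\zeta)\le C\abs{F(\tau\zeta)}\le C\tau\abs\zeta .
\end{equation*}
Therefore every sequence $\tau\to0$ has a subsequence along which $F_\tau$ converges locally uniformly to a holomorphic Lipschitz map $F_0:\Cx^2\to\Cx^m$. By Liouville's theorem, $F_0$ is linear. So the limit $h_0$ of $h_\tau$ maps $\Cx^2$ bijectively onto an affine part of a projective plane, and
\begin{equation*}
\int_{\Cx^2}h_0^*\Omega_{FS}^2=1 .
\end{equation*}

The minors of the differentials of a uniformly convergent, uniformly Lipschitz sequence converge weakly-$*$ in $L^\infty$ (see \cite[Chapter 8]{Dacorogna}). Thus $h_\tau^*\Omega_{FS}^2\to h_0^*\Omega_{FS}^2$ weakly-$*$ on bounded sets. In the variable $\zeta$, the coefficients of $\theta$ are $O(\tau^2)$. It follows that, for every $R>0$ and along the subsequence,
\begin{equation*}
\int_{\abs z\le R\tau}\sigma_{\epsilon,\tau}\longrightarrow\int_{\abs\zeta\le R}h_0^*\Omega_{FS}^2 .
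\end{equation*}
By \eqref{eqn:outside}, the rest of $B_p$ makes a nonnegative contribution. Letting $R\to\infty$ proves \eqref{eqn:mass}.

Now Lemma \ref{lem:total} and \eqref{eqn:outside} give
\begin{equation*}
\int_S(c_1(L)+\theta)^2=\int_S\sigma_{\epsilon,\tau}\ge\int_W\sigma_{\epsilon,\tau}+\sum_p\int_{B_p}\sigma_{\epsilon,\tau}.
\end{equation*}
Let first $\tau\to0$ and then $\epsilon\to0$. Lemma \ref{lem:key} follows from \eqref{eqn:shell} and \eqref{eqn:mass}.

\section{The genus bound}\label{sec:proof}
We apply Lemma \ref{lem:key} to a complexification of the chord joining two points of the curve.

\subsection{The chord map}
Let $u_a:\Sigma_a\to\Real^k$, $a=1,2$, be two $A$-curves. Let $\mu_a$ be the energy form of $u_a$, that is, the two-form on $\Sigma_a$ with
\begin{equation*}
\mu_a(\xi,j\xi)=\frac12\left(\abs{du_a(\xi)}^2+\abs{du_a(j\xi)}^2\right).
\end{equation*}
Its integral is $E(u_a)$. We keep the same notation for its pullback to $S=\Sigma_1\times\Sigma_2$, which is a closed semi-positive $(1,1)$-form. Define $f:S\to\Cx^k$ by
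\begin{equation}\label{eqn:chord}
f(x,y)=\bigl(I-iA(u_1(x))\bigr)\bigl(u_1(x)-u_2(y)\bigr).
\end{equation}
Its real part is $u_1(x)-u_2(y)$. So $\abs f\ge\abs{u_1(x)-u_2(y)}$, and $f$ vanishes exactly where $u_1(x)=u_2(y)$.

\begin{lem}\label{lem:chord}
For every tangent vector $\xi$ of $S$,
\begin{equation*}
|\db f(\xi)|^2\le\ell^2\,(\mu_1+\mu_2)(\xi,j\xi)\,\abs f^2 .
\end{equation*}
\end{lem}
\begin{proof}
Write $\xi=(\xi_1,\xi_2)$ and set
\begin{equation*}
p=u_1(x),\quad q=u_2(y),\quad w=p-q,\quad v_a=du_a(\xi_a),\quad v_a'=du_a(j\xi_a).
\end{equation*}
By \eqref{eqn:main}, $A(p)v_1=v_1'$ and $A(p)v_1'=-v_1$. The same relations hold for $A(q)$, $v_2$ and $v_2'$. Hence
\begin{equation}\label{eqn:kill}
(I-iA(p))(v_1+iv_1')=0,\qquad (I-iA(q))(v_2+iv_2')=0 .
\end{equation}
Differentiating \eqref{eqn:chord}, we find
\begin{equation*}
df(\xi)=(I-iA(p))(v_1-v_2)-i\,dA_p(v_1)w .
\end{equation*}
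Together with \eqref{eqn:kill}, this gives
\begin{equation*}
2\db f(\xi)=i\bigl(A(p)-A(q)\bigr)(v_2+iv_2')-i\bigl(dA_p(v_1)w+i\,dA_p(v_1')w\bigr).
\end{equation*}
The matrices here are real. By \eqref{eqn:lip}, the squared norms of the two terms are at most $\ell^2\abs w^2(\abs{v_2}^2+\abs{v_2'}^2)$ and $\ell^2\abs w^2(\abs{v_1}^2+\abs{v_1'}^2)$. Therefore
\begin{equation*}
4|\db f(\xi)|^2\le2\ell^2\abs w^2\sum_{a=1}^2\left(\abs{v_a}^2+\abs{v_a'}^2\right)=4\ell^2\abs w^2(\mu_1+\mu_2)(\xi,j\xi).
\end{equation*}
Since $\abs w\le\abs f$, the lemma follows.
\end{proof}

When the two curves are the same, $f$ vanishes along the diagonal $\Delta\subset\Sigma\times\Sigma$, and we divide out this zero. Let $s_\Delta$ be the holomorphic section of $\mathcal O(\Delta)$ with divisor $\Delta$, and let $L=\mathcal O(-\Delta)$.

\begin{lem}\label{lem:divide}
If $u_1=u_2=u$, then $F=f/s_\Delta$ extends to a Lipschitz section of $L^{\oplus k}$ over $\Sigma\times\Sigma$. Its zero set is $Z(u)$, and it satisfies the inequality of Lemma \ref{lem:chord} almost everywhere.
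\end{lem}
\begin{proof}
Away from $\Delta$, the section $F$ is locally a nonvanishing holomorphic multiple of $f$, so all the claims hold there.

Near a point of $\Delta$, let $z=s+it$ be a holomorphic coordinate on $\Sigma$. We use $\zeta=z(x)-z(y)$ and $z(y)$ as coordinates on $\Sigma\times\Sigma$. In a suitable holomorphic frame, $F=f/\zeta$. Since $f$ is smooth and vanishes on $\set{\zeta=0}$, we can write
\begin{equation*}
f=a\zeta+b\bar\zeta
\end{equation*}
with $a$ and $b$ smooth. On $\Delta$ we have $b=\partial f/\partial\bar\zeta$, which is zero by Lemma \ref{lem:chord}. Hence $\abs b\le C\abs\zeta$. As the gradient of $\bar\zeta/\zeta$ is $O(1/\abs\zeta)$, the function
\begin{equation*}
F=a+b\,\bar\zeta/\zeta
\end{equation*}
is continuous and has bounded gradient off $\Delta$. So it is Lipschitz.

On $\Delta$, using $u_t=Au_s$ and $Au_t=-u_s$, we get
\begin{equation*}
F=\frac{\partial f}{\partial\zeta}=\frac12(I-iA)(u_s-iu_t)=u_s-iu_t .
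\end{equation*}
This vanishes exactly at the critical points of $u$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main1}}
For (ii), the function $f$ has finitely many zeros by Lemma \ref{lem:simple}. By Lemma \ref{lem:chord}, it satisfies \eqref{eqn:hyp} with $L$ trivial and $\theta=\Lambda(\mu_1+\mu_2)$. Since $\mu_1^2=\mu_2^2=0$,
\begin{equation*}
\int_S\theta^2=2\Lambda^2E(u_1)E(u_2).
\end{equation*}
So \eqref{eqn:bezout} follows from Lemma \ref{lem:key}.

For (i), write $E=E(u)$ and take $F$ and $L$ from Lemma \ref{lem:divide}. For every $\kappa\ge1$, the hypothesis \eqref{eqn:hyp} holds with $\theta=\Lambda(\mu_1+\kappa\mu_2)$. The class $c_1(L)$ is Poincar\'e dual to $-\Delta$, and the normal bundle of $\Delta$ is $T\Sigma$. Hence
\begin{equation*}
\int_Sc_1(L)^2=2-2g,\qquad\int_Sc_1(L)\wedge\theta=-(1+\kappa)\Lambda E,\qquad\int_S\theta^2=2\kappa\Lambda^2E^2 .
\end{equation*}
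Lemma \ref{lem:key} now gives
\begin{equation}\label{eqn:final}
\#Z(u)\le2-2g-2(1+\kappa)\Lambda E+2\kappa\Lambda^2E^2 .
\end{equation}
For $\kappa=1$, this is \eqref{eqn:genus}. Dividing \eqref{eqn:final} by $\kappa$ and letting $\kappa\to\infty$, we obtain $\Lambda E(\Lambda E-1)\ge0$. Since $u$ is not constant, $\Lambda E\ge1$. This completes the proof.

\subsection{Compactness and cones}
\begin{proof}[Proof of Corollary \ref{cor:compact}]
By Section \ref{sub:examples} and Theorem \ref{thm:main1}, the estimates hold with $C=\Lambda^2$. We may take the same $\Lambda$ for $J$ and for all $J_i$ with $i$ large. So the genus of $u_i$ is bounded, and along a subsequence it is a constant $g\le(\Lambda E_0-1)^2$. Gromov's theorem then gives the limit.

It remains to count the nodes. Suppose that there are $n\ge1$ of them, and that the limit has $V_0$ constant and $V_1$ nonconstant components. Each nonconstant component covers a simple curve, so its energy is at least $1/\Lambda$. Hence $1\le V_1\le\Lambda E_0$. If the component $v$ has genus $g_v$ and carries $n_v$ nodal points, then
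\begin{equation*}
\sum_v(2g_v-2+n_v)=2g-2,\qquad n=g-1+V_0+V_1-\sum_vg_v .
\end{equation*}
In the first sum, a constant component contributes at least $1$ by stability, and any other component contributes at least $-1$. Therefore $V_0\le2g-2+V_1$, and
\begin{equation*}
n\le3g+2V_1\le3(\Lambda E_0-1)^2+2\Lambda E_0\le3\Lambda^2E_0^2 .\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cone}]
Let $\phi$ be the calibration and define $A$ by
\begin{equation*}
\langle A(p)v,w\rangle=\phi(p,v,w).
\end{equation*}
Then $A$ is linear in $p$, and $\norm{A(p)}\le\abs p$ because $\phi$ has comass at most one. So \eqref{eqn:lip} holds with $\ell=1$. If $e_1,e_2$ is an oriented orthonormal basis of the tangent plane of the link at $p$, then $\phi(p,e_1,e_2)=1$. As in \eqref{eqn:calibrated}, it follows that the inclusion of the link, with its induced complex structure, is an $A$-curve. It is simple, and its energy is the area $4\pi\Theta$ of the link. Thus $\Lambda E=4\Theta$, and \eqref{eqn:genus} is the desired bound.
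\end{proof}

\section{Minimal surfaces}\label{sec:minimal}
In this section, $u:\Sigma\to N$ is a nonconstant weakly conformal harmonic map, and $C$ denotes constants that depend only on $N$ (and on $J_0$ at the end).

The harmonic map equation says that $\partial u$ is holomorphic for the Koszul--Malgrange structure on $u^*TN\otimes\Cx$ (see \cite{MM}). So near a branch point of order $m$, we have $u_z=z^me$ with $e$ smooth, isotropic and nonzero. The real and imaginary parts of $e$ span the tangent plane, which therefore defines a smooth oriented subbundle $T\subset u^*TN$.

\subsection{The Gauss lift}
Let $\mathrm{Gr}\to N$ be the bundle of oriented two-planes. The Levi-Civita connection splits its tangent space at a plane $P\subset T_yN$ as
\begin{equation*}
T_yN\oplus\mathrm{Hom}(P,P^\perp),
\end{equation*}
and we give $\mathrm{Gr}$ the corresponding metric. Let $j_P$ be the rotation by $\pi/2$ in $P$, extended by zero on $P^\perp$. Define an endomorphism of $T\mathrm{Gr}$ by
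\begin{equation*}
A_0(v,B)=(j_Pv,\ B\circ j_P).
\end{equation*}
The Gauss lift $\hat u:\Sigma\to\mathrm{Gr}$ sends $x$ to the plane $T_x$.

\begin{lem}\label{lem:gauss}
The Gauss lift satisfies $d\hat u\circ j=A_0\circ d\hat u$ and $E(\hat u)\le C(E(u)+g)$. If $u$ is prime, then $\hat u$ is simple.
\end{lem}
\begin{proof}
Away from the branch points,
\begin{equation*}
d\hat u(\xi)=\bigl(du(\xi),\ \II(du(\xi),\cdot)\bigr),
\end{equation*}
where $\II$ is the second fundamental form. Since $\II$ is symmetric and trace free, $\II(j_Pv,w)=\II(v,j_Pw)$. This proves the equation off the branch points, and it holds everywhere by continuity.

Let $b$ be the total order of the branch points and $K_N(T)$ the sectional curvature of the tangent plane. The Gauss equation and the Gauss--Bonnet formula give
\begin{equation*}
\frac12\int_\Sigma\abs{\II}^2dA=\int_\Sigma K_N(T)\,dA-2\pi(2-2g+b)\le CE(u)+4\pi g .
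\end{equation*}
The left hand side is $E(\hat u)-E(u)$, which proves the energy bound.

By Lemma \ref{lem:simple}, $\hat u=v\circ\varphi$ with $v$ simple and $\varphi$ holomorphic. Projecting to $N$, we see that $u$ also factors through $\varphi$. If $u$ is prime, $\varphi$ has degree one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
The lifts $\hat u_1$ and $\hat u_2$ are simple and have different images. The pairs at which the oriented tangent planes agree are those with $\hat u_1(x)=\hat u_2(y)$. Their number is bounded by \eqref{eqn:bezout} and Lemma \ref{lem:gauss}. To count the pairs at which the orientations are opposite, repeat the argument with the conjugate complex structure on the domain of $u_2$.
\end{proof}

\subsection{The twistor lift}
Now let $N$ be an oriented four-manifold. Its twistor space $\mathrm{Tw}$ is the unit sphere bundle of the rank three bundle $\Lambda^2_+TN$. A point of $\mathrm{Tw}$ is an orthogonal complex structure on a tangent space of $N$, compatible with the orientation. Let $e_1,e_2$ and $e_3,e_4$ be oriented orthonormal frames of $T$ and $\nu$. The twistor lift of $u$ is
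\begin{equation*}
\psi=\frac1{\sqrt2}(e_1\wedge e_2+e_3\wedge e_4):\Sigma\to\mathrm{Tw}.
\end{equation*}
By the theorem of Eells and Salamon \cite{ES}, $\psi$ is holomorphic for a fixed almost complex structure on $\mathrm{Tw}$. This structure preserves the horizontal and vertical spaces, and rotates the vertical spaces by $\pi/2$. Write $D$ for the connection on $u^*\Lambda^2_+TN$. In a holomorphic coordinate $s+it$, we then have
\begin{equation}\label{eqn:vertical}
D_t\psi=\pm\,\psi\times D_s\psi,
\end{equation}
with a fixed sign that depends only on the orientation convention.

\begin{proof}[Proof of Theorem \ref{thm:main3}]
As in Lemma \ref{lem:gauss}, $\psi$ is simple because $u$ is prime. Corollary \ref{cor:compact} gives $g\le CE(\psi)^2$, where
\begin{equation*}
E(\psi)=E(u)+\frac12\int_\Sigma\abs{D\psi}^2 .
\end{equation*}

Consider the plane bundle $\psi^\perp\subset u^*\Lambda^2_+TN$. It is spanned by the real and imaginary parts of $(e_1+ie_2)\wedge(e_3+ie_4)$. So its Euler number is $\tau_+(u)$, up to sign. By the Gauss equation, the curvature form of the induced connection on $\psi^\perp$ is, up to sign,
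\begin{equation*}
\langle\psi,D_s\psi\times D_t\psi\rangle\,ds\wedge dt+\rho .
\end{equation*}
Here $\rho$ is a component of the pullback of the curvature of $\Lambda^2_+TN$, so $\int_\Sigma\abs\rho\le CE(u)$. By \eqref{eqn:vertical}, the first term is $\pm\frac12\abs{D\psi}^2ds\wedge dt$ with a fixed sign. Integrating, we obtain
\begin{equation*}
\frac12\int_\Sigma\abs{D\psi}^2\le2\pi\abs{\tau_+(u)}+CE(u).
\end{equation*}
Therefore $g\le C(E(u)+\abs{\tau_+(u)})^2$. Reversing the orientation of $N$ changes the sign of $e(\nu)$ and gives the same bound with $\tau_-$. This proves the first statement.

For the second, orient $N$ by $J_0$, so that $J_0$ is a section $\psi_0$ of $\mathrm{Tw}$. If $\psi(x)=-\psi_0(u(x))$, then $T_x$ is a $J_0$-complex line with the reversed orientation, which is excluded. Hence $\psi$ is homotopic to $\psi_0\circ u$ along great circles in the fibers, and $\psi^\perp$ is isomorphic to $u^*(\psi_0^\perp)$. Its Euler number is then the integral over $\Sigma$ of the pullback of a fixed two-form on $N$. So $\abs{\tau_+(u)}\le CE(u)$, and the first statement gives $g\le CE(u)^2$.
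\end{proof}

\begin{thebibliography}{DIW21}

\bibitem[Bel14]{Bellettini}
C.~Bellettini, \emph{Semi-calibrated 2-currents are pseudoholomorphic, with applications}, Bull. Lond. Math. Soc. 46 (2014).

\bibitem[CZ26]{CZ}
D.~R. Cheng and X.~Zhou, \emph{Existence of classical minimal surfaces in $4$ and $5$-manifolds}, arXiv:2606.24754.

\bibitem[Dac08]{Dacorogna}
B.~Dacorogna, \emph{Direct methods in the calculus of variations}, 2nd ed., Springer, 2008.

\bibitem[Dem93]{Demailly}
J.-P. Demailly, \emph{Monge--Amp\`ere operators, Lelong numbers and intersection theory}, in Complex analysis and geometry, Plenum, 1993.

\bibitem[DGR22]{DGR}
F.~Da~Lio, M.~Gianocca and T.~Rivi\`ere, \emph{Morse index stability for critical points to conformally invariant Lagrangians}, preprint, 2022.

\bibitem[DIW21]{DIW}
A.~Doan, E.-N. Ionel and T.~Walpuski, \emph{The Gopakumar--Vafa finiteness conjecture}, arXiv:2103.08221.

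\bibitem[DRS26]{DRS}
F.~Da~Lio, T.~Rivi\`ere and D.~Schlagenhauf, \emph{Improved Morse index stability for sequences of harmonic maps from degenerating Riemann surfaces}, arXiv:2604.17495.

\bibitem[DW21]{DW1}
A.~Doan and T.~Walpuski, \emph{Castelnuovo's bound and rigidity in almost complex geometry}, Adv. Math. 379 (2021).

\bibitem[DW23]{DW2}
A.~Doan and T.~Walpuski, \emph{Counting embedded curves in symplectic $6$-manifolds}, Comment. Math. Helv. 98 (2023).

\bibitem[ES85]{ES}
J.~Eells and S.~Salamon, \emph{Twistorial construction of harmonic maps of surfaces into four-manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).

\bibitem[Ful98]{Fulton}
W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Gro85]{Gromov}
M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem[HL82]{HL}
R.~Harvey and H.~B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982).

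\bibitem[HL22]{HiL}
J.~Hirsch and T.~Lamm, \emph{Index estimates for sequences of harmonic maps}, preprint, 2022.

\bibitem[Hum97]{Hummel}
C.~Hummel, \emph{Gromov's compactness theorem for pseudo-holomorphic curves}, Birkh\"auser, 1997.

\bibitem[Kus89]{Kusner}
R.~Kusner, \emph{Comparison surfaces for the Willmore problem}, Pacific J. Math. 138 (1989).

\bibitem[Law70]{Lawson}
H.~B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970).

\bibitem[McD91]{McDuff}
D.~McDuff, \emph{The local behaviour of holomorphic curves in almost complex $4$-manifolds}, J. Differential Geom. 34 (1991).

\bibitem[MM88]{MM}
M.~J. Micallef and J.~D. Moore, \emph{Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes}, Ann. of Math. 127 (1988).

\bibitem[MS12]{MS}
D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

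\bibitem[MW95]{MW}
M.~J. Micallef and B.~White, \emph{The structure of branch points in minimal surfaces and in pseudoholomorphic curves}, Ann. of Math. 141 (1995).

\bibitem[Par96]{Parker}
T.~H. Parker, \emph{Bubble tree convergence for harmonic maps}, J. Differential Geom. 44 (1996).

\bibitem[PW93]{PW}
T.~H. Parker and J.~G. Wolfson, \emph{Pseudo-holomorphic maps and bubble trees}, J. Geom. Anal. 3 (1993).

\bibitem[QY26]{QY}
H.~Qian and H.~Yin, \emph{On the blow-up of harmonic maps from surfaces to homogeneous manifolds}, arXiv:2604.02931.

\bibitem[Rup23]{Rupflin}
M.~Rupflin, \emph{Low energy levels of harmonic maps into analytic manifolds}, arXiv:2303.00389.

\bibitem[SU81]{SU}
J.~Sacks and K.~Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. 113 (1981).

\bibitem[Wen23]{Wendl}
C.~Wendl, \emph{Transversality and super-rigidity for multiply covered holomorphic curves}, Ann. of Math. 198 (2023).

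\bibitem[Yin22]{Yin}
H.~Yin, \emph{Higher-order neck analysis of harmonic maps and its applications}, Ann. Global Anal. Geom. 62 (2022).

\bibitem[Zin11]{Zinger}
A.~Zinger, \emph{A comparison theorem for Gromov--Witten invariants in the symplectic category}, Adv. Math. 228 (2011).

\end{thebibliography}
\end{document}
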